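# Cutoff at the entropic time on special linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any finite symmetric generating set of any Zariski-dense subgroup of $\mathrm{SL}_d(\mathbb Z)$. We prove that, along a set of primes of density one, the random walk on $\mathrm{SL}_d(\mathbb F_p)$ has total-variation cutoff at time $\log|\mathrm{SL}_d(\mathbb F_p)|/h$, where $h$ is the asymptotic entropy of the walk on the infinite group. We also prove that for all fixed $d,k\ge2$, the Cayley graph of $\mathrm{PSL}_d(\mathbb F_q)$ on $k$ random generators has cutoff at the same time as a Ramanujan graph of its size and degree. No sharp spectral bound is used. The main tool is an optimal zero estimate: after $n$ steps, the walk avoids with high probability any given hypersurface of degree $e^{\sigma n}$, provided $\sigma<h/(d^2-1)$.

## 1. Introduction

For a random walk on a finite group, let $\mathrm{TV}(t)$ be the total-variation distance between its law after $\lfloor t\rfloor$ steps and the uniform law. A sequence of walks has *cutoff at time* $t_*$ if, for every $\varepsilon\in(0,1)$,
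$$\mathrm{TV}((1-\varepsilon)t_*)\to1\qquad\text{and}\qquad\mathrm{TV}((1+\varepsilon)t_*)\to0.$$

Peres conjectured in 2004 that simple random walk has cutoff on every family of bounded-degree transitive expanders. Chapman and Parzanchevski [CP] proved cutoff for the special generators of $\mathrm{PGL}_d(\mathbb F_q)$ that come from Ramanujan complexes. They point out that for $d\ge3$ *every* generating set of the integral group gives expanders on reduction, and that cutoff is unknown for these families. We answer this question for $\mathrm{SL}_d$ and almost all primes. The answer also covers $d=2$ and thin subgroups.

### 1.1. Results

Throughout, $d\ge2$ and $D=d^2-1$. Given a finitely supported probability measure $\mu$ on a group, let $g_1,g_2,\dots$ be independent with law $\mu$, and let $\mu^n$ be the law of $X_n=g_1\cdots g_n$. With $H$ denoting Shannon entropy, the asymptotic entropy is $h=\lim H(X_n)/n$. It is positive if the support of $\mu$ generates a nonamenable group, and
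$$-\tfrac1n\log\mu^n(X_n)\to h\quad\text{almost surely};\tag{1.1}$$
see [KV]. For simple random walk on the free group $F_k$ we have $h=\frac{k-1}{k}\log(2k-1)$.

Call $\mu$ *admissible* if it is a finitely supported symmetric probability measure on $\mathrm{SL}_d(\mathbb Z)$ whose support generates a Zariski-dense subgroup of $\mathrm{SL}_d$.

**Theorem A (fixed generators).** *Let $\mu$ be admissible. Consider its reduction to $\mathrm{SL}_d(\mathbb F_p)$, and put*
$$t_p=\frac{\log|\mathrm{SL}_d(\mathbb F_p)|}{h}.$$
*For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that:*

1. *$\mathrm{TV}((1-\varepsilon)t_p)\to1$ as $p\to\infty$;*
2. *$\mathrm{TV}((1+\varepsilon)t_p)\le p^{-\delta}$ for all but $O(x^{1-\delta})$ primes $p\le x$.*

*In particular, there is cutoff at time $t_p$ along a set of primes of natural density one.*

For example, the generators $\left(\begin{smallmatrix}1&\pm3\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\ \pm3&1\end{smallmatrix}\right)$ of Lubotzky's 1–2–3 problem give cutoff at time $6\log_3p$ for almost all $p$.

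**Theorem B (random generators).** *Fix $d,k\ge2$ and let $q\to\infty$ through all prime powers. Choose $s_1,\dots,s_k\in\mathrm{PSL}_d(\mathbb F_q)$ independently and uniformly. Consider simple random walk with steps $s_i^{\pm1}$, and put*
$$t_q=\frac{k}{k-1}\log_{2k-1}|\mathrm{PSL}_d(\mathbb F_q)|.$$
*For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that:*

1. *$\mathrm{TV}((1-\varepsilon)t_q)\to1$, uniformly in the $s_i$;*
2. *$\mathrm{TV}((1+\varepsilon)t_q)\le q^{-\delta}$ with probability $1-O(q^{-\delta})$.*

This is the cutoff time of Ramanujan graphs [LP], and it is the smallest possible for $2k$-regular graphs.

The walk on $F_k$ has speed $(k-1)/k$. Hence, in the graphs of Theorem B, with high probability almost all pairs among the $N$ vertices are at the optimal distance $(1+o(1))\log_{2k-1}N$. The same holds in Theorem A, for almost all primes, when the generators are free. Rivin and Sardari [RS] predicted this value for the diameter of random Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$.

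The main step toward Theorem A is the following estimate. A *form* is a homogeneous polynomial in the $d^2$ matrix entries.

**Theorem C (zero estimate).** *Let $\mu$ be admissible and $0<\sigma<h/D$. There are $C,\kappa>0$ such that, for every $n$ and every nonzero complex form $F$,*
$$\mathbf P\big(F(X_n)=0\big)\le C\,(e^{-\sigma n}\deg F)^{\kappa}.\tag{1.2}$$

The threshold $h/D$ is optimal. By (1.1), the walk lies with high probability in a set of $e^{(h+o(1))n}$ matrices, and some nonzero form of degree $e^{(h/D+o(1))n}$ vanishes on that set.

We do not rule out exceptional primes in Theorem A, and we only show that the cutoff window is $o(t_*)$. We do not settle Peres' conjecture for general transitive expanders.

### 1.2. Previous work

The graphs in Theorems A and B are known to be expanders, by Bourgain–Gamburd [BG], Bourgain–Varjú [BoV] and Breuillard–Green–Guralnick–Tao [BGGT2]. Becker and Breuillard [BB2] recently obtained uniform expansion results for almost all primes. Expansion determines the mixing time up to a constant factor. To our knowledge, this was the best general result in either setting.

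Earlier cutoff theorems for bounded-degree transitive expanders rest on essentially optimal expansion hypotheses. These include the Ramanujan property [LP, CP, DEP], related spectral conditions [BL], Sarnak–Xue density [GK] and long-range expansion [Al]. No such hypothesis is known for arbitrary integral generators, or for two random generators, even in $\mathrm{SL}_2(\mathbb F_p)$. A separate literature, stemming from a conjecture of Aldous and Diaconis, lets the number of random generators tend to infinity.

For affine chains on the line, cutoff at an entropic time for most moduli or parameters was obtained by Eberhard–Varjú [EV] and, conditionally, by Breuillard–Varjú [BrV].

Exponential escape from a fixed subvariety is well known [Ao, BB1], and expansion modulo primes gives (1.2) for some small $\sigma>0$. The content of Theorem C is the optimal exponent.

### 1.3. Method

Suppose the walk is concentrated on a small set modulo many primes. Interpolation then produces one integral form of low degree that vanishes, over $\mathbb Z$, with substantial probability. This contradicts Theorem C (Section 3). This step follows Walsh's use of Siegel's lemma in sieve theory [Wa]. Its analogue for random generators follows Dvir's polynomial method [Dv].

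To prove Theorem C we intersect translates of a hypersurface until the dimension stabilizes, as in the zero estimates of transcendence theory [Ph]. We then use expansion of the action *on subvarieties* to find a new hypersurface of smaller degree, and iterate (Section 2).

The exact rate of this expansion is controlled by Furstenberg entropies of partial flag varieties (Sections 4 and 6). We bound these in Section 5 by an inequality of Kakeya–Brascamp–Lieb type; compare [ZK, Du]. Its proof uses the Calabi–Yau theorem, in the spirit of Demailly's mass concentration [De].

## 2. The zero estimate

Let $K$ be an algebraically closed field, and view $\mathrm{PGL}_d(K)$ as an open subset of $\mathbb P^D$. Let $\mathcal V_c$ be the set of irreducible closed subvarieties of $\mathbb P^D$ of codimension $c$ that meet $\mathrm{PGL}_d$.

The group $\mathrm{SL}_d(K)$ acts on $\mathcal V_c$ by left multiplication and preserves degrees. The orbit map at an invertible matrix has finite fibres, so
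$$\text{the stabilizer of any }Y\in\mathcal V_c\text{ is an algebraic group of dimension at most }D-c.\tag{2.1}$$

For a finite subset $\mathcal B$ of a set on which the walk acts, define the finite set
$$\mathcal B_{m,\eta}=\{y:\ \mathbf P(X_my\in\mathcal B)\ge e^{-\eta m}\}.$$
For $\tau,\eta>0$, we call a finitely supported measure $\mu$ on $\mathrm{SL}_d(K)$ *$(\tau,\eta,m_0)$-expanding* if
$$|\mathcal B_{m,\eta}|\le e^{-c\tau m}|\mathcal B|\qquad\text{for all }m\ge m_0,\ 1\le c\le D,\text{ and finite }\mathcal B\subset\mathcal V_c.\tag{2.2}$$

A nonabelian free subgroup of $\mathrm{SL}_d(K)$ is *strongly dense* if all its noncyclic subgroups are Zariski dense.

**Proposition 2.1.** *Let $0<\tau<h/D$. In each of the following cases, $\mu$ is $(\tau,\eta,m_0)$-expanding for some $\eta$ and $m_0$.*

*(a) $\mu$ is admissible and $K=\mathbb C$.*

*(b) $\mu$ is simple random walk on a strongly dense free subgroup of rank $k$ in $\mathrm{SL}_d(K)$. Here $\eta$ and $m_0$ depend only on $d,k,\tau$.*

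This is proved in Sections 4–6. Theorem C follows from part (a) and the next proposition.

**Proposition 2.2.** *Let $\mu$ be $(\tau,\eta,m_0)$-expanding, with support of size $r$, and let $0<\sigma<\tau$. Then (1.2) holds for all nonzero forms over $K$, with $C$ and $\kappa$ depending only on $d,r,\sigma,\tau,\eta,m_0$.*

*Proof.* We use two standard facts.

**Bézout.** If $Z\subset\mathbb P^D$ is cut out by forms of degree at most $\Delta$, then the degrees of its irreducible components of codimension $c$ sum to at most $\Delta^c$. See [Fu, §12.3].

**Interpolation.** A union of irreducible varieties of codimension $c\ge1$ and total degree $N$ lies in a hypersurface of degree at most $DN^{1/c}$. Indeed, by Chardin's bound [Ch], vanishing on the union imposes at most $N\binom{e+D-c}{D-c}$ linear conditions on forms of degree $e$. For $e=\lfloor DN^{1/c}\rfloor$ we have
$$\binom{e+D}{D}\Big/\binom{e+D-c}{D-c}\ge(1+e/D)^c>N.$$

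For a closed set $Z\subset\mathbb P^D$, put
$$Z_c=\{x\in Z:\dim_xZ\le D-c\},$$
where $\dim_x Z$ is the largest dimension of a component through $x$. For real $\Delta>0$, let $f_c(n,\Delta)$ be the supremum of $\mathbf P(X_n\in Z_c)$ over all $Z$ cut out by forms of degree at most $\Delta$. We must bound $f_1$. Note that $f_{D+1}=0$, and that $f_c(n,\Delta)=0$ for $c\ge1$ and $\Delta<1$.

*Step 1: a recursion.* We claim that for $n\ge m\ge m_0$ and $1\le c\le D$,
$$
\begin{aligned}
f_c(n,\Delta)\le{}& e^{-\eta m}f_1(n-m,r^m\Delta)+2^{r^m}f_{c+1}(n-m,\Delta)\\
&+f_1(n-m,De^{-\tau m}\Delta).
\end{aligned}\tag{2.3}
$$
Fix $Z$. We may assume that one of its defining forms, say $F$, is nonzero. Put
$$A(x)=\{a\in\operatorname{supp}\mu^m:ax\in Z_c\},\qquad Z^A=\bigcap_{a\in A}a^{-1}Z.$$
Then
$$\mathbf P(X_n\in Z_c)=\sum_x\mu^{n-m}(x)\,\mu^m(A(x)).$$
If $A(x)$ is nonempty, then $x\in Z^{A(x)}$ and $\dim_xZ^{A(x)}\le D-c$. We divide these $x$ into three classes.

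(i) *Those with $\mu^m(A(x))<e^{-\eta m}$.* They are zeros of $\prod_{a\in\operatorname{supp}\mu^m}F(a\,\cdot)$, a nonzero form of degree at most $r^m\Delta$. They contribute at most the first term of (2.3).

(ii) *The remaining ones with $\dim_xZ^{A(x)}<D-c$.* Each lies in $(Z^A)_{c+1}$ for one of at most $2^{r^m}$ sets $A$. Each $Z^A$ is cut out in degree at most $\Delta$. They contribute at most the second term.

(iii) *All others.* Such an $x$ lies on some $Y\in\mathcal V_c$ contained in $Z^{A(x)}$. For $a\in A(x)$, the variety $aY\subset Z$ passes through $ax$, where $Z$ has local dimension at most $D-c$. Hence $aY$ is an irreducible component of $Z$.

Let $\mathcal B$ be the set of components of $Z$ that belong to $\mathcal V_c$. Since $\mu^m(A(x))\ge e^{-\eta m}$, we have $Y\in\mathcal B_{m,\eta}$. Apply (2.2) separately to the members of $\mathcal B$ of each degree, and then apply Bézout. The members of $\mathcal B_{m,\eta}$ have total degree at most $e^{-c\tau m}\Delta^c$. By interpolation, class (iii) lies in a hypersurface of degree at most $De^{-\tau m}\Delta$. It therefore contributes at most the third term, which proves (2.3).

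*Step 2: solving the recursion.* Choose $\kappa>0$ with $\kappa(\log r+\sigma)<\eta$. Then
$$\gamma(m):=e^{-\eta m}(re^{\sigma})^{\kappa m}+(De^{-(\tau-\sigma)m})^\kappa\longrightarrow0.$$
Put $b_1=1$. Successively for $c=1,\dots,D$, choose an integer $m_c\ge\max(m_0,1)$ with $\gamma(m_c)\le b_c/2$, and put
$$b_{c+1}=\tfrac12\,b_c\,2^{-r^{m_c}}e^{-\kappa\sigma m_c}.$$
We claim that, for all $c,n,\Delta$,
$$f_c(n,\Delta)\le Cb_c(\Delta e^{-\sigma n})^\kappa.$$
For $n\le\max_c m_c$ this holds if $C$ is large, because $f_c\le1$ and $f_c$ vanishes for $\Delta<1$. For larger $n$, apply (2.3) with $m=m_c$ and use induction on $n$:
$$f_c(n,\Delta)\le C\Big(\gamma(m_c)+2^{r^{m_c}}e^{\kappa\sigma m_c}b_{c+1}\Big)(\Delta e^{-\sigma n})^\kappa\le Cb_c(\Delta e^{-\sigma n})^\kappa.$$
The case $c=1$ gives (1.2). ∎

## 3. From the zero estimate to cutoff

In both theorems, the walk on the finite group $\mathsf G$ is the image of a fixed walk $\mu$ on an infinite group, which is $F_k$ in Theorem B. The claimed cutoff time is $t_*=\log|\mathsf G|/h$.

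**Lower bounds.** Let $n=\lfloor(1-\varepsilon)t_*\rfloor$. By (1.1), $X_n$ lies with probability $1-o(1)$ in a set of size at most $e^{(1+\varepsilon)hn}\le|\mathsf G|^{1-\varepsilon^2}$. This proves part 1 of both theorems.

**Expansion.** For the upper bounds we need a constant $\rho<1$ that bounds the norm of the walk operator on mean-zero functions.

- By [BoV, Theorem 1], a finite symmetric set generating a Zariski-dense subgroup of $\mathrm{SL}_d(\mathbb Z)$ generates $\mathrm{SL}_d(\mathbb F_p)$ for all large $p$, and the Cayley graphs are expanders. Apply this to $\operatorname{supp}\mu^2$, which generates a subgroup of index at most two in $\langle\operatorname{supp}\mu\rangle$. Convolution by $\mu^2$ is the square of a self-adjoint operator, so we obtain $\rho$ in Theorem A.
- By [BGGT2, Theorem 1.2], a random pair in $\mathrm{PSL}_d(\mathbb F_q)$ satisfies such a norm bound with probability $1-O(q^{-c})$, with constants depending only on $d$. Applying this to $s_1,s_2$ gives $\rho=\rho(d,k)$ in Theorem B.

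The next lemma is the usual way to finish a mixing argument with a spectral gap; compare [BL].

**Lemma 3.1.** *Suppose $|\mathsf G|\asymp T^D$ and the image $\bar\mu$ of $\mu$ satisfies the norm bound $\rho$. Fix $\varepsilon\in(0,1)$ and put*
$$n=\Big\lceil\frac{D\log T}{h}\Big\rceil,\qquad A=\{x\in\mathsf G:\bar\mu^n(x)>T^{-D(1-\varepsilon)}\}.\tag{3.1}$$
*There is $C_0=C_0(h,\rho)$ such that, for large $T$,*
$$\mathrm{TV}((1+C_0\varepsilon)t_*)\le\bar\mu^n(A)+T^{-\varepsilon}.$$

*Proof.* Split $\bar\mu^n$ into its restrictions to $A$ and to the complement of $A$. The second part has squared $\ell^2$ norm at most $T^{-D(1-\varepsilon)}$. By Cauchy–Schwarz,
$$\mathrm{TV}(n+s)\le\bar\mu^n(A)+\rho^s\big(|\mathsf G|\,T^{-D(1-\varepsilon)}\big)^{1/2}.$$
Take $s=\lceil D\varepsilon\log T/\log(1/\rho)\rceil$. The last term is then $O(T^{-D\varepsilon/2})$, and $D\ge3$. ∎

We call $A$ the *heavy set*. It has at most $T^{D(1-\varepsilon)}$ elements. It remains to show that it usually has small mass.

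### Proof of Theorem A

Let $T$ be large, and let $p$ range over the primes in $[T,2T]$. Define $n$ and the heavy sets $A_p\subset\mathrm{SL}_d(\mathbb F_p)$ by (3.1). Put
$$\Delta=\lceil T^{1-\varepsilon/2}\rceil,\qquad N=\binom{\Delta+D}{D},\qquad R=\prod_pp^{|A_p|}.$$
Then $N\gg T^{D(1-\varepsilon/2)}$ and $\log R\ll T^{1+D(1-\varepsilon)}$.

There are more than $R$ forms of degree $\Delta$ with integer coefficients in $[0,R^{1/N}]$. So two of them agree modulo $p$ on $A_p$, for every $p$. Their difference $F$ is a nonzero form that vanishes modulo $p$ on $A_p$, for every $p$. Its coefficients have absolute value at most $\exp O(T^{1-D\varepsilon/2})$.

The entries of $X_n$ are at most $e^{O(n)}$ in absolute value. Hence, if $F(X_n)\ne0$,
$$\log|F(X_n)|\ll T^{1-\varepsilon/2}\log T.$$
In that case the integer $F(X_n)$ has only $O(T^{1-\varepsilon/2})$ prime divisors in $[T,2T]$. Since $X_n\bmod p\in A_p$ implies $p\mid F(X_n)$, we get
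$$\sum_p\mathbf P(X_n\bmod p\in A_p)\le 2T\,\mathbf P(F(X_n)=0)+O(T^{1-\varepsilon/2}).$$

Apply Theorem C with $\sigma=(1-\varepsilon/4)h/D$, so that $e^{-\sigma n}\Delta\le2T^{-\varepsilon/4}$. The right side above is then $O(T^{1-3\delta})$ for some $\delta\in(0,\varepsilon/6]$. So the heavy set has mass at most $T^{-2\delta}$ for all but $O(T^{1-\delta})$ of the primes. For the nonexceptional primes, Lemma 3.1 gives
$$\mathrm{TV}((1+C_0\varepsilon)t_p)\le p^{-\delta}.$$
Summing over dyadic $T$ and rescaling $\varepsilon$ proves part 2.

The exceptional sets for $\varepsilon=1/2,1/3,\dots$ have density zero in the primes. A diagonal argument gives one set of density zero that contains all but finitely many elements of each. Cutoff holds along its complement. ∎

### Proof of Theorem B

We may sample $s=(s_1,\dots,s_k)$ from $\mathrm{SL}_d(\mathbb F_q)^k$ and then project. Let $K$ be an algebraic closure of the function field of $\mathrm{SL}_d^k$ over $\mathbb F_q$. Let $\mathbf s\in\mathrm{SL}_d(K)^k$ be the generic tuple.

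We claim that $\mathbf s$ freely generates a strongly dense group. By [BGGT1, Theorem 1.1], $\mathrm{SL}_d(K')$ contains a strongly dense free group of rank two for every uncountable algebraically closed field $K'\supset\mathbb F_q$. It therefore contains one of rank $k$, with free generators $s'$. The tuple $s'$ is a specialization of $\mathbf s$, so $\mathbf s$ satisfies no nontrivial group relation.

Let $\Lambda\le F_k$ be noncyclic. No nonzero form of a given degree vanishes on $\Lambda(s')$. This says that a certain determinant, whose entries are monomials evaluated at words of $\Lambda$, is nonzero at $s'$. It is then nonzero at $\mathbf s$. Hence $\Lambda(\mathbf s)$ is Zariski dense, which proves the claim.

By Propositions 2.1(b) and 2.2, the estimate (1.2) holds for the walk $X_n(\mathbf s)$ over $K$. It holds for every $\sigma<h/D$, with constants independent of $q$.

Take $T=q$ in (3.1). Let $A_s\subset\mathrm{PSL}_d(\mathbb F_q)\subset\mathbb P^D(\mathbb F_q)$ be the heavy set of the tuple $s$. Put $\beta=\varepsilon/(2k+2)$ and $\Delta=\lceil q^{1-\beta}\rceil$.

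Omitting the last diagonal entry of each matrix leaves $kD$ algebraically independent coordinates on $\mathrm{SL}_d^k$. Consider the polynomials $F(s,x)$ over $\mathbb F_q$ that have degree at most $\Delta$ in these coordinates and are homogeneous of degree $\Delta$ in $x$. They form a space of dimension
$$\binom{\Delta+kD}{kD}\binom{\Delta+D}{D}\gg q^{(k+1)D-D\varepsilon/2}.$$
There are at most $q^{(k+1)D-D\varepsilon}$ pairs $(s,x)$ with $x\in A_s$. So for large $q$ some nonzero $F$ vanishes at all of them. Note that $F(\mathbf s,\cdot)$ is a nonzero form over $K$.

For a word $w$ of length at most $n$, the function $s\mapsto F(s,w(s))$ is given by a polynomial of degree $O(\Delta n)$. Suppose it is nonzero at $\mathbf s$. Its zero set in $\mathrm{SL}_d^k$ then has dimension at most $kD-1$ and degree $O(\Delta n)$. It therefore contains at most a proportion $O(\Delta n/q)$ of the $\mathbb F_q$-points. Averaging over the random word $X_n$ gives
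$$\mathbf E_s\,\mathbf P(X_n(s)\in A_s)\le\mathbf P\big(F(\mathbf s,X_n(\mathbf s))=0\big)+O(\Delta n/q).$$
By (1.2) with $\sigma=(1-\beta/2)h/D$, this is $O(q^{-3\delta})$ for some $\delta>0$. So the heavy set has mass at most $q^{-2\delta}$ with probability $1-O(q^{-\delta})$. Lemma 3.1 completes the proof, after decreasing $\delta$ and rescaling $\varepsilon$. ∎

The rest of the paper proves Proposition 2.1. From now on $\Gamma$ is the group generated by the support of $\mu$.

## 4. Expansion from Furstenberg entropy

Let $\Gamma$ act continuously on a compact metrizable space $\mathcal X$. A probability measure $\nu$ on $\mathcal X$ is *stationary* if $\sum_g\mu(g)\,g\nu=\nu$. Its *Furstenberg entropy* is
$$h(\nu)=\sum_g\mu(g)\,\mathrm{KL}(g\nu\,\|\,\nu),$$
where $\mathrm{KL}$ is relative entropy. The Radon–Nikodym cocycle identity gives
$$\sum_a\mu^m(a)\,\mathrm{KL}(a\nu\,\|\,\nu)=m\,h(\nu).\tag{4.1}$$

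**Lemma 4.1.** *Suppose every stationary measure on $\mathcal X$ has Furstenberg entropy greater than $h_1$. Then there are $\eta>0$ and $m_0$ with the following property. If a subgroup $\Lambda\le\Gamma$ fixes a probability measure on $\mathcal X$, then*
$$|\mathcal B_{m,\eta}|\le e^{-h_1m}|\mathcal B|\qquad\text{for all }m\ge m_0\text{ and all finite }\mathcal B\subset\Gamma/\Lambda.$$

*Proof.* For a random pair $(g,y)$ with $g\in\operatorname{supp}\mu$, put
$$\mathcal I(g,y)=\mathrm{KL}\big(\operatorname{law}(g,y)\,\|\,\mu\otimes\operatorname{law}(y)\big).$$
This is convex and weakly lower semicontinuous in the joint law. It does not increase when $y$ is passed through a Markov kernel. If $y$ takes finitely many values, it equals $-H(g\mid y)-\mathbf E\log\mu(g)$.

Suppose $|\mathcal B_{m,\eta}|>e^{-h_1m}|\mathcal B|$. Choose $y_0$ uniformly in $\mathcal B_{m,\eta}$. Given $y_0$, sample $(a_1,\dots,a_m)$ from $\mu^{\otimes m}$ conditioned on $a_m\cdots a_1y_0\in\mathcal B$. Put $y_i=a_iy_{i-1}$.

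The conditioning event has probability at least $e^{-\eta m}$. The chain rule for relative entropy gives
$$\sum_{i=1}^m\mathcal I(a_i,y_{i-1})\le\sum_{i=1}^m\mathcal I\big(a_i,(y_0,a_1,\dots,a_{i-1})\big)\le\eta m.$$
The pairs $(a_i,y_i)$ and $(a_i,y_{i-1})$ determine each other, so
$$H(y_i)-H(y_{i-1})=\mathcal I(a_i,y_i)-\mathcal I(a_i,y_{i-1}).$$
Also $H(y_m)-H(y_0)\le\log(|\mathcal B|/|\mathcal B_{m,\eta}|)<h_1m$. Summing over $i$, we obtain
$$\sum_{i=1}^m\mathcal I(a_i,y_i)\le(h_1+\eta)m.$$

The $\Lambda$-fixed measure defines an equivariant map $y\mapsto\theta_y$ from $\Gamma/\Lambda$ to probability measures on $\mathcal X$. Choose $i$ uniformly in $\{1,\dots,m\}$ and put $g=a_i$. Conditionally on everything so far, sample $v$ from $\theta_{y_{i-1}}$. Then $gv$ has conditional law $\theta_{y_i}$. Therefore
$$\mathcal I(g,v)\le\eta,\qquad\mathcal I(g,gv)\le h_1+\eta,\qquad\|\operatorname{law}(gv)-\operatorname{law}(v)\|_{TV}\le1/m.$$

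If the lemma fails, we obtain such pairs $(g,v)$ with $\eta\to0$ and $m\to\infty$. Take a weak limit on the compact space $\operatorname{supp}\mu\times\mathcal X$. By the first inequality, the limit has the form $\mu\otimes\nu$. By the third, $\nu$ is stationary. By the second, $h(\nu)\le h_1$. This is a contradiction. ∎

## 5. The entropy of partial flag varieties

In this section $\mu$ is admissible. Let $G=\mathrm{SL}_d(\mathbb C)$, and let $B$ be its upper triangular subgroup. Lie algebras are denoted by Fraktur letters.

Let $Q=LN\supset B$ be a parabolic subgroup, where $L$ is block diagonal and $N$ is the unipotent radical. Put $L'=[L,L]$. Let $M_Q$ be the smallest normal subgroup of $Q$ containing $L'$. It is a connected algebraic group, and its Lie algebra is the ideal of $\mathfrak q$ generated by $\mathfrak l'$.

We use the following classical results of Furstenberg, Guivarc'h, Guivarc'h–Raugi and Goldsheid–Margulis; see [BQ, Chapters 4, 6, 10, 14].

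- **(R1)** The Lyapunov exponents $\lambda_1>\dots>\lambda_d$ of a Zariski-dense walk on $\mathrm{SL}_d(\mathbb R)$ are distinct.
- **(R2)** $\Gamma$ acts strongly irreducibly and proximally on every irreducible algebraic representation $V$ of $G$. Hence $\mathbb P(V)$ carries a unique stationary measure $\nu_V$.
- **(R3)** For a Hermitian norm on $V$, the integrals $\int\log\big(|\langle v,\phi\rangle|/\|v\|\big)\,d\nu_V([v])$ are bounded below, uniformly over unit vectors $\phi$.

Write $Q(V)$ for the stabilizer of the highest weight line of $V$. By (R2), each $G/Q$ has a unique stationary measure $\nu_Q$. Moreover $\nu_V$ is the image of $\nu_{Q(V)}$ under the embedding $G/Q(V)\to\mathbb P(V)$.

**Theorem 5.1.** *For every parabolic subgroup $Q\supset B$,*
$$h(\nu_Q)\ge\Big(1-\frac{\dim M_Q}{D}\Big)h.$$

For $Q=B$ the group $M_Q$ is trivial, and this is Ledrappier's theorem [Le].

Write $M=M_Q$ and $j=\dim M$. For $\zeta=gQ$, put $M_\zeta=gMg^{-1}$. This is well defined because $M$ is normal in $Q$.

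Give $\mathfrak g$ the Hilbert–Schmidt inner product. For a positive definite Hermitian operator $A$ on $\mathfrak g$, let $\det(A|W)$ be the determinant of its compression to a subspace $W$, with $\det(A|0)=1$.

**Lemma 5.2.** *There is a constant $C$, independent of $A$, such that*
$$\int\log\det(A|\mathfrak m_\zeta)\,d\nu_Q(\zeta)\ge\frac jD\log\det A-C.$$

*Proof.* Let $P_W$ be the orthogonal projection onto $W$. Jensen's inequality, applied in an eigenbasis of the compression, gives
$$\log\det(A|W)\ge\operatorname{tr}(P_W\log A).$$
The adjoint representation is irreducible, so the average of $P_{\mathrm{Ad}(u)\mathfrak m}$ over $u\in\mathrm{SU}(d)$ is $(j/D)\,\mathrm{Id}$. Hence $\det(A|\mathfrak m_\zeta)\ge(\det A)^{j/D}$ for some $\zeta\in G/Q$.

Let $v_\zeta\in\bigwedge^j\mathfrak g$ be a unit Plücker vector of $\mathfrak m_\zeta$. Since $B$ normalizes $\mathfrak m$, these vectors span an irreducible module $V$. Let $A_V$ be the compression of $\bigwedge^jA$ to $V$. Then $\det(A|\mathfrak m_\zeta)=\langle A_Vv_\zeta,v_\zeta\rangle$, so the top eigenvalue of $A_V$ is at least $(\det A)^{j/D}$. If $\phi$ is a corresponding unit eigenvector, then for all $\zeta$
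$$\det(A|\mathfrak m_\zeta)\ge(\det A)^{j/D}|\langle v_\zeta,\phi\rangle|^2.$$
The equivariant map $\zeta\mapsto[v_\zeta]$ sends $\nu_Q$ to $\nu_V$. Now apply (R3). ∎

*Proof of Theorem 5.1.* The positive constants $c,C$ below are independent of $m$, $a$ and $\zeta$.

*Step 1: the walk stays near a coset of $M$.* Apply Oseledets' theorem to the transposed products. Almost surely there is $u\in\mathrm{SO}(d)$ whose columns $u_i$ satisfy
$$\tfrac1m\log\|X_m^{\mathsf T}u_i\|\to\lambda_i.$$
The flag $uB$ is the orthogonal complement of the Oseledets filtration. So $X_m^{-1}uB$ is the same function of $(g_{m+1},g_{m+2},\dots)$ as $uB$ is of $(g_1,g_2,\dots)$. Put $\xi=uQ$. Then
$$\xi\text{ and }X_m^{-1}\xi\text{ have law }\nu_Q,\text{ and }X_m^{-1}\xi\text{ is independent of }X_m.\tag{5.1}$$

Let $\alpha_m=\operatorname{diag}(e^{m\lambda_1},\dots,e^{m\lambda_d})$ and write $X_m=u\alpha_mw_m$. Every row of $w_m$ has norm $e^{o(m)}$ almost surely, and $0\le\log\|w_m\|\le Cm$. Hence $\mathbf E\log\|w_m\|=o(m)$.

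Choose measurably $u_\zeta\in\mathrm{SU}(d)$ with $u_\zeta Q=\zeta$. Define
$$r_\zeta=u_\zeta\alpha_m,\qquad \ell(a,\zeta)=\min\{\|w\|:\ w\in G,\ a\in r_\zeta Mw\}.$$
The matrix $u_\xi^{-1}u$ is unitary and lies in $Q$. So it equals $lt$ with $l\in L'$ and $t$ diagonal unitary. Since $\alpha_m$ normalizes $L'$, we have $X_m\in r_\xi M\,tw_m$. Thus
$$\mathbf E\log\ell(X_m,\xi)=o(m).\tag{5.2}$$

*Step 2: a Kähler form adapted to $\mu^m$.* Extend the inner product on $\mathfrak g$ to a right-invariant Hermitian metric on $G$. Its volume form $dx$ is a bi-invariant Haar measure.

Let $O$ be the unit ball about the identity. It is symmetric, relatively compact and invariant under conjugation by $\mathrm{SU}(d)$. Since $\Gamma$ is discrete, the sets $aO$, $a\in\Gamma$, have bounded overlap.

By Yau's theorem [Ya], every smooth positive volume form of mass one on $\mathbb P^D(\mathbb C)$ equals $\Omega^D$ for a Kähler form $\Omega$ in the hyperplane class.

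Fix a nonnegative, smooth, compactly supported function $\chi\ge1_O$ on $G$. Push the form $\sum_a\mu^m(a)\chi(a^{-1}x)\,dx$ forward along the $d$-sheeted covering $\pi:G\to\mathrm{PGL}_d(\mathbb C)\subset\mathbb P^D$. Its mass is independent of $m$. Add the Fubini–Study volume form, normalize, and apply Yau's theorem.

Pulling back to $G$, we obtain a Kähler form, still denoted $\Omega$, such that
$$\Omega^D\ge c\,\mu^m(a)\,dx\ \text{ on each }aO,\qquad\int_{gMz}\Omega^j\le C\ \text{ for all }g,z\in G.\tag{5.3}$$
The second bound holds because the closure of $\pi(gMz)$ is a linear image of the closure of $\pi(M)$, and so has the same degree. When $j=0$, integration of $\Omega^j$ means counting points.

Let $A_a(x)$ be the positive definite operator on $\mathfrak g$ that represents the Hermitian form $Z\mapsto|aZx|_\Omega^2$. For $a\in\operatorname{supp}\mu^m$, define
$$J(a,\zeta)=\int_O\det\big(A_a(x)\,|\,\mathfrak m_\zeta\big)\,dx.$$
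By (5.3), $\det A_a(x)\ge c\,\mu^m(a)$ for $x\in O$. Jensen's inequality in $x$ and Lemma 5.2 give
$$\int\log J(a,\zeta)\,d\nu_Q(\zeta)\ge\frac jD\log\mu^m(a)-C.\tag{5.4}$$

*Step 3: an upper bound for $J$.* Let $dn$ be the induced volume on $M_\zeta$. The tangent space of $M_\zeta z$ at $nz$ is $\mathfrak m_\zeta nz$. So, for a constant $c_j>0$,
$$\int_{aM_\zeta z\,\cap\, aO}\Omega^j=c_j\int_{M_\zeta}1_O(nz)\det\big(A_a(nz)\,|\,\mathfrak m_\zeta\big)\,dn.$$
Integrate over $z\in O^2=O\cdot O$, and keep only $n\in O\cap M_\zeta$. For such $n$ we have $nO^2\supset O$. The volume of $O\cap M_\zeta$ does not depend on $\zeta$. Hence
$$J(a,\zeta)\le C\int_{O^2}\Big(\int_{aM_\zeta z\,\cap\, aO}\Omega^j\Big)dz.\tag{5.5}$$

Fix $b>0$ with $\int_G\|z\|^{-b}dz<\infty$. Given $a$ and $\zeta$, let $w$ attain the minimum that defines $\ell(a,\zeta)$. Then
$$aM_{a^{-1}\zeta}=M_\zeta\, a=r_\zeta Mw.$$
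Apply (5.5) at $a^{-1}\zeta$, and take $wz$ as the new variable of integration. On $wO^2$ the norm is at most $C\ell(a,\zeta)$, so
$$\ell(a,\zeta)^{-b}J(a,a^{-1}\zeta)\le C\int_G\|z\|^{-b}\Big(\int_{r_\zeta Mz\,\cap\, aO}\Omega^j\Big)dz.$$
Sum over $a$, using bounded overlap and (5.3). For every $\zeta$ we obtain
$$\sum_{a\in\operatorname{supp}\mu^m}\ell(a,\zeta)^{-b}J(a,a^{-1}\zeta)\le C.\tag{5.6}$$

*Step 4: entropy.* Apply Gibbs' inequality to the conditional law of $X_m$ given $\xi$, with the weights in (5.6). This gives
$$H(X_m\mid\xi)\le-\mathbf E\log J(X_m,X_m^{-1}\xi)+b\,\mathbf E\log\ell(X_m,\xi)+C.$$
By (5.1), (5.2) and (5.4), the right side is at most $\frac jDH(X_m)+o(m)$.

On the other hand, given $X_m=a$, the point $\xi$ has law $a\nu_Q$. So (4.1) gives
$$H(X_m\mid\xi)=H(X_m)-m\,h(\nu_Q).$$
Divide by $m$ and let $m\to\infty$. ∎

## 6. Stabilizers, and the proof of Proposition 2.1

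The next lemma is close to the local structure theorem of Brion, Luna and Vust [BLV]. Its proof uses three standard facts [PV].

- **Chevalley.** An algebraic subgroup with no nontrivial characters is the stabilizer of a vector in some representation.
- **Rosenlicht.** The codimension of a generic orbit equals the transcendence degree of the field of rational invariants.
- **Kostant–Rosenlicht.** Orbits of a unipotent group on an affine variety are closed. In particular, its homogeneous spaces are affine.

**Lemma 6.1.** *Let $S\le G$ be a connected algebraic subgroup with $S=[S,S]$. There is an irreducible representation $V$ of $G$ such that*
$$V^S\ne0\qquad\text{and}\qquad\dim M_{Q(V)}\le\dim S.$$
*Moreover, $V$ can be taken from a finite list that depends only on $d$.*

*Proof.* *Choice of $V$.* By Chevalley's theorem, $G/S$ is an orbit in a representation, and hence is quasi-affine.

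Let $U^-$ be the lower unitriangular group. The $U^-$-invariant regular functions on $G/S$ are spanned by the functions $gS\mapsto\phi(gv)$. Here $V$ is irreducible, $v\in V^S$, and $\phi$ is a lowest weight vector of $V^*$. Multiplying such functions shows that the highest weights with $V^S\ne0$ are closed under addition.

So we can choose $V$ with $V^S\neq0$ whose highest weight involves every fundamental weight that occurs in any of these highest weights. Write $Q(V)=Q=LN$. Let $N^-$ be the opposite unipotent radical, and put $R=L'N^-\supset U^-$. By the choice of $V$, the group $R$ fixes all the vectors $\phi$ above. Thus every $U^-$-invariant regular function on $G/S$ is $R$-invariant.

*Generic conjugates of $S$ cover $L'$.* A $U^-$-invariant rational function on $G/S$ is a quotient of $U^-$-invariant regular functions. Indeed, its ideal of denominators is a nonzero $U^-$-module, and so contains a nonzero fixed vector. Therefore $U^-$ and $R$ have the same rational invariants, and $\dim U^-x=\dim Rx$ for generic $x=gS$. Since $U^-x$ is closed and $Rx$ is irreducible, $U^-x=Rx$.

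Let $E$ be the image of $R\cap gSg^{-1}$ in $R/N^-=L'$. We have shown that $U^-\cap L'$ acts transitively on $L'/E$. So $L'/E$ is affine, and its $(U^-\cap L')$-invariant functions are constant. Every irreducible $L'$-submodule of $\mathbb C[L'/E]$ contains a nonzero such function. Hence $\mathbb C[L'/E]=\mathbb C$, and $E=L'$. For generic $g$ we conclude that
$$\text{for each }e\in\mathfrak l'\text{ there is }e^-\in\mathfrak n^-\text{ with }e+e^-\in\mathrm{Ad}(g)\mathfrak s.\tag{6.1}$$

*Degeneration.* Let $\psi$ be a cocharacter of the centre of $L$ with positive weights on $\mathfrak n$. Let $w$ be a Plücker vector of $\mathfrak s$, and let $W$ be the span of $Gw$. Let $W_{\rm top}$ be the space of largest $\psi$-weight in $W$. It is annihilated by $\mathfrak n$.

For generic $g$, (6.1) holds and $gw$ has a nonzero component $w_0$ in $W_{\rm top}$. As $t\to\infty$, the subalgebra $\mathrm{Ad}(\psi(t)g)\mathfrak s$ converges to a subalgebra $\mathfrak s_0$ with Plücker vector $w_0$. This subalgebra is normalized by $\mathfrak n$, and it contains $\mathfrak l'$ by (6.1).

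Hence $\mathfrak s_0$ contains the ideal of $\mathfrak l'+\mathfrak n$ generated by $\mathfrak l'$. That ideal is stable under the diagonal torus, so it is the Lie algebra of $M_Q$. Therefore $\dim M_Q\le\dim\mathfrak s_0=\dim S$.

*Finiteness.* The perfect subalgebras of $\mathfrak g$ of dimension $j$ form a locally closed subset of a Grassmannian. Each is the Lie algebra of a connected perfect algebraic subgroup. We have covered this set by the countably many closed sets $\{\mathfrak s:V^{\mathfrak s}\ne0\}$ with $\dim M_{Q(V)}\le j$. An irreducible complex variety is not a countable union of proper closed subsets, so finitely many of these sets suffice. ∎

### Proof of Proposition 2.1

It suffices to prove (2.2) within each orbit $\Gamma/\Lambda\subset\mathcal V_c$, with constants independent of the orbit. By (2.1), the Zariski closure $\overline\Lambda$ has dimension at most $D-c$.

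(a) Let $S$ be the last term of the derived series of the identity component of $\overline\Lambda$. Then $S$ is connected, perfect and normal in $\overline\Lambda$, and $\overline\Lambda/S$ is virtually solvable.

Take $V$ from Lemma 6.1. The group $\Lambda$ acts on $V^S$ through a virtually solvable, hence amenable, quotient. So it fixes a probability measure on $\mathbb P(V^S)\subset\mathbb P(V)$. By Theorem 5.1, the unique stationary measure on $\mathbb P(V)$ satisfies
$$h(\nu_V)\ge\Big(1-\frac{\dim S}{D}\Big)h\ge\frac{ch}{D}>c\tau.$$
Lemma 4.1, with $\mathcal X=\mathbb P(V)$ and $h_1=c\tau$, gives (2.2) on this orbit. Only finitely many pairs $(V,c)$ occur, so we may take the smallest $\eta$ and the largest $m_0$ among them.

(b) Here $\Lambda$ is not Zariski dense, so it is cyclic. Fix an embedding of the abstract group $F_k$ in $\mathrm{SL}_2(\mathbb Z)$. Its image is Zariski dense. Let $F_k$ act through this embedding on $\mathcal X=\mathbb P^1(\mathbb C)$.

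The cyclic group $\Lambda$ fixes a probability measure on $\mathcal X$. By Theorem 5.1 for $\mathrm{SL}_2$ and $Q=B$, the unique stationary measure on $\mathcal X$ has entropy at least $h>D\tau$. Lemma 4.1 with $h_1=D\tau$ gives (2.2). The space $\mathcal X$ and the action on it depend only on $k$, so the constants depend only on $d,k,\tau$. ∎

This completes the proofs of Theorems A, B and C.
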